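\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathsf{G}}
\newcommand{\h}{\mathsf{H}}
\newcommand{\n}{\mathsf{N}}
\newcommand{\z}{\mathsf{Z}}
\newcommand{\q}{\mathsf{Q}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\s}{\mathsf{S}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\lieh}{\mathfrak{h}}
\newcommand{\liea}{\mathfrak{a}}
\newcommand{\lien}{\mathfrak{n}}
\newcommand{\liel}{\mathfrak{l}}
\newcommand{\lies}{\mathfrak{s}}
\newcommand{\liei}{\mathfrak{i}}
\newcommand{\lieu}{\mathfrak{u}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
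\newcommand{\kk}{\mathbb{K}}
\newcommand{\reg}{\mathcal{R}}
\DeclareMathOperator{\SL}{\mathsf{SL}}
\DeclareMathOperator{\GL}{\mathsf{GL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Rank two centralizers]{Rank two centralizers acting on locally homogeneous manifolds: non-existence of compact forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a simple Lie group and $\h$ a non-compact semisimple subgroup. We prove that no closed manifold is locally modelled on $\g/\h$ if the centralizer of $\h$ contains a two-dimensional split torus which is not tangent to the $\h$-orbits on any complex flag variety. Completeness is not assumed. The torus takes the place of the higher rank semisimple group in work of Zimmer and Labourie-Mozes-Zimmer. The theorem applies to $\SL_{m+2}(\rr)/\h$ for every non-compact, absolutely simple and absolutely irreducible $\h<\SL_m(\rr)$ outside two explicit families.
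\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\h$ be a closed subgroup of a Lie group $\g$. A manifold is \textit{locally modelled} on $\g/\h$ if it has an atlas with values in $\g/\h$ whose coordinate changes are locally given by elements of $\g$. The obvious closed examples are \textit{compact quotients} $\Gamma\backslash\g/\h$ by discrete groups acting freely and properly. For reductive $\g$ and $\h$ it is conjectured that there are essentially no others, but this is open (see Kassel-Morita-Tholozan \cite[Section 8]{KMT}). Hence ruling out closed manifolds locally modelled on $\g/\h$ is a harder task than ruling out compact quotients, and it is the task we take up here.

A great deal is known about compact quotients, through work of Kobayashi \cite{Kob}, Benoist \cite{Ben}, Margulis \cite{Mar}, Tholozan \cite{Tho} and others. Recently Kassel-Tholozan \cite{KT} and Kassel-Morita-Tholozan \cite{KMT} excluded many further spaces. These arguments start from a proper action on the whole of $\g/\h$, which a general geometric structure does not provide.

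Two kinds of obstruction are available without completeness. The first is cohomological, and was developed by Benoist-Labourie \cite{BL} and Morita \cite{Mor1,Mor2}. The second is dynamical and goes back to Zimmer \cite{Zim}. It rests on the observation that the centralizer of $\h$ in $\g$ acts on every closed manifold locally modelled on $\g/\h$. Zimmer and Labourie-Mozes-Zimmer \cite{LMZ} applied cocycle superrigidity to this action, and their method was pushed further by Labourie-Zimmer \cite{LZ} and Constantine \cite{Con}. All these papers need a \textit{semisimple} group of higher rank inside the centralizer. For an irreducible subgroup $\h<\SL_m(\rr)$, they therefore concern $\SL_n(\rr)/\h$ only when $n\geq m+3$.

We show that an \textit{abelian} group of rank two is enough, under an algebraic condition which is usually satisfied. In particular we reach the case $n=m+2$. Here is a first consequence, in which $\kk$ is $\rr$ or $\cc$ and $\SL_m(\kk)$ is embedded as a diagonal block.

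\begin{cor}[See Subsection \ref{subsec: linear}]\label{cor: forms}
Let $\h<\SL_m(\kk)$ be a connected non-compact semisimple subgroup preserving a non-degenerate symmetric or skew-symmetric bilinear form. If $n\geq m+2$, then no closed manifold is locally modelled on $\SL_n(\kk)/\h$.
\end{cor}

For irreducible simple subgroups the bilinear form can be dispensed with, apart from two families.

\begin{cor}[See Subsection \ref{subsec: linear}]\label{cor: irreducible}
Let $\h<\SL_m(\kk)$ be a connected non-compact semisimple subgroup whose Zariski closure in $\SL_m(\cc)$ is simple and irreducible. Assume that this closure is neither $\SL_m(\cc)$ with $m\geq 3$, nor $\SL_{2l+1}(\cc)$ acting on $\Lambda^2\cc^{2l+1}$ with $l\geq 2$. If $n\geq m+2$, then no closed manifold is locally modelled on $\SL_n(\kk)/\h$.
\end{cor}

Individual spaces in these lists can be excluded by the cohomological obstructions. We know of no earlier result covering either list when $n=m+2$.

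\subsection{Main results}

Throughout the paper $\g$ is a connected linear Lie group whose Lie algebra $\lieg$ is simple, and $\h<\g$ is a connected non-compact semisimple subgroup with Lie algebra $\lieh$. A \textit{split plane centralizing} $\h$ is a two-dimensional abelian subalgebra $\liea\subset\lieg$ which commutes with $\lieh$ and consists of hyperbolic elements, that is, elements $a$ for which $\ad a$ is diagonalizable over $\rr$. Such a plane exists exactly when the centralizer of $\h$ has real rank at least two.

Let $\g_\cc$ be the simply connected complex group with Lie algebra $\lieg\otimes\cc$, and let $V_\lambda$ be its irreducible module of highest weight $\lambda$.

\begin{dfn}\label{dfn: nontangent}
The plane $\liea$ is \textit{non-tangent} to $\h$ if for every fundamental weight $\omega$ of $\g_\cc$ there is some $k\geq 1$ such that $V_{k\omega}^*$ contains two $\lieh$-invariant eigenvectors of $\liea$ with different weights.
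\end{dfn}

The quotient of two such vectors is an $\lieh$-invariant rational function on the flag variety associated to $\omega$ which is not $\liea$-invariant. By Rosenlicht's theorem, the definition thus says that on no flag variety of $\g_\cc$ are the vector fields of $\liea$ all tangent to the generic orbits of the complexification of $\h$. We will not use this reformulation.

\begin{thm}[See Section \ref{sec: nonexistence}]\label{thm: main}
Suppose that some split plane centralizing $\h$ is non-tangent to $\h$. Then no closed manifold is locally modelled on $\g/\h$.
\end{thm}

No assumption is made on the real rank of $\h$, on the developing map or on the holonomy group. The hypothesis passes from $\h$ to its non-compact semisimple subgroups. Subsection \ref{subsec: involutions} gives a criterion for it which applies to all types of $\g$.

\subsection{Outline of the proof}

Let $M$ be a closed manifold locally modelled on $\g/\h$. The group $\exp(\liea)$ acts on $M$ and on a principal $\h$-bundle over it, preserving a volume. The Lyapunov exponents of the action on the bundle are recorded by a linear map $c:\liea\to\lieh$. We prove that $c=0$ and that $c\neq 0$.

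The first statement is obtained by adapting the high entropy method of Einsiedler-Katok \cite{EK1,EK2}. The map $c$ determines a grading of $\lieg$ by linear forms on $\liea$, and so a unipotent subgroup $\n_r$ for each ray $r$ of $\liea^*$. A motion along $\n_r$ changes the Oseledets splitting, and there is exactly one element of $\n_r\cap\h$ which restores it. The splitting thus defines a measurable section of $\n_r\to\n_r/(\n_r\cap\h)$. We show that this section does not change when one moves along a different, non-opposite ray (Lemma \ref{lem: rays}). In \cite{EK1,EK2} the corresponding product lemma uses an element acting isometrically on the leaves. No such element is available here, and we use absolute continuity instead.

It follows that commutators of two such motions preserve the sections attached to the intermediate rays. A group preserving a section cannot meet $\h$ (Proposition \ref{prop: commutators}). On the other hand, non-tangency forces these commutators to fill every non-zero weight space of $\lieg$ (Section \ref{sec: algebra}). So $\lieh$ has no non-zero weight, and $c=0$.

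The second statement is an instance of Ledrappier's invariance principle \cite{Led,AV}. We derive it from the entropy formula, as Brown-Rodriguez Hertz-Wang \cite{BRW2} do for lattice actions. If $c=0$, we obtain a measure on the bundle which is invariant under all of $\lieg$, although a parabolic subgroup of $\h$ rescales it (Proposition \ref{prop: nonzero}).

\subsection{Final remarks and future directions}

Theorem \ref{thm: main} does not settle the best known case of the problem, namely $\SL_n(\rr)/\SL_m(\rr)$. For $n=m+2$ and $m\geq 3$ the group $\SL_m$ has an open orbit on a Grassmannian, and the algebraic step of our proof fails (Example \ref{ex: failure}). The dynamical steps remain valid. For $n=m+1$ the centralizer has rank one, and Section \ref{sec: commutators} gives no information. We do not know whether the conclusion of Theorem \ref{thm: main} holds for every centralizer of real rank at least two.

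Little is lost by taking $\h$ semisimple. If $\h$ is connected and reductive with compact center, a closed manifold modelled on $\g/\h$ carries a torus bundle modelled on $\g/[\h,\h]$. The case in which the center contains a non-trivial hyperbolic element is treated in \cite{BL}.

\subsection{Organization of the paper}

Section \ref{sec: action} sets up the action of the centralizer and its Lyapunov exponents. Stable leaves are described in Section \ref{sec: leaves}, and the commutator argument is carried out in Section \ref{sec: commutators}. Section \ref{sec: algebra} is purely algebraic and is the only place where non-tangency enters the proof. We prove Theorem \ref{thm: main} in Section \ref{sec: nonexistence} and deduce the corollaries in Section \ref{sec: examples}.

\section{The action of the centralizer}\label{sec: action}

We fix a closed connected manifold $M$ locally modelled on $\g/\h$ and a split plane $\liea$ centralizing $\h$. Note that $\liea\cap\lieh=0$, because $\lieh$ has trivial center.

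\subsection{The frame bundle}\label{subsec: bundle}

Let $\mathrm{dev}:\widetilde M\to\g/\h$ be the developing map, and set
\[
\widetilde P:=\{(x,g)\in\widetilde M\times\g:\mathrm{dev}(x)=g\h\},\qquad P:=\pi_1(M)\backslash\widetilde P .
\]
Then $P$ is a principal right $\h$-bundle over $M$, and the projection $D:\widetilde P\to\g$ is a local diffeomorphism. Pulling back left-invariant vector fields, we regard $\lieg$ as a Lie algebra of vector fields on $P$. They need not be complete.

We say that a connected subgroup $\n<\g$ \textit{acts at} $p\in P$ if, for a lift $\widetilde p$ of $p$, the map $n\mapsto D(\widetilde p)n$ lifts to a continuous map $\n\to\widetilde P$ sending $1$ to $\widetilde p$. Such a lift is unique, and we denote its projection to $P$ by $n\mapsto pn$. In that case $\n$ also acts at $pn$, and $(pn)n'=p(nn')$.

The vector fields in $\liea$ are $\h$-invariant. They descend to the compact manifold $M$, so they are complete on $M$ and on $P$. We write the resulting action as $p\mapsto pe^a$. It preserves the smooth probability measure $\vol$ on $M$ induced by the invariant measure of $\g/\h$.

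Fix an $\h$-invariant Riemannian metric on $P$, and let $|Y|_p$ be the length of $Y\in\lieg$ at $p$. Thus $|Y|_{ph}=|\Ad(h)Y|_p$. By compactness of $M$ there is some $\varepsilon>0$ with the following property. If $|Y|_p\leq\varepsilon$, then the flow of $Y$ from $p$ is defined up to time one, and its endpoint $p'$ satisfies
\begin{equation}\label{eq: small}
d(p,p')\leq 2|Y|_p\quad\text{and}\quad \tfrac12|\cdot|_p\leq|\cdot|_{p'}\leq 2|\cdot|_p .
\end{equation}

\subsection{Lyapunov exponents}

We use the Oseledets theorem for abelian groups (see \cite{BRW1}), applied to the action $[p,Y]\mapsto[pe^a,Y]$ on the vector bundle $P\times_\h\lieg$. Over an invariant conull subset of $M$ it gives a measurable invariant splitting $\lieg=\bigoplus_{\chi\in\liea^*}\lieg_\chi(p)$ such that
\[
\log|Y|_{pe^a}=\chi(a)+o(|a|)\qquad\text{for } Y\in\lieg_\chi(p)\setminus\{0\}.
\]
The angles between the summands decay subexponentially. Almost every fiber of a measurable invariant subbundle is the sum of its intersections with these summands.

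\begin{lem}\label{lem: c}
For $p$ over an invariant conull set there is a linear map $c_p:\liea\to\lieh$, whose values are commuting hyperbolic elements, such that $\ad c_p(a)$ acts on $\lieg_\chi(p)$ by $\chi(a)$. Moreover $c_{ph}=\Ad(h)^{-1}c_p$ and $c_{pe^a}=c_p$.
\end{lem}

\begin{proof}
Let $\delta(a)$ be the operator acting on $\lieg_\chi(p)$ by $\chi(a)$. The Lie bracket is uniformly bounded for the norms $|\cdot|_q$, $q\in P$. Therefore $[\lieg_\chi,\lieg_{\chi'}]\subset\lieg_{\chi+\chi'}$, and $\delta(a)$ is a derivation. It preserves $\lieh$, so it agrees there with $\ad c_p(a)$ for a unique $c_p(a)\in\lieh$. These elements are hyperbolic, commute with one another and are killed by $\delta(a)$.

Decompose $\lieg$ into irreducible $\h$-submodules. Each of them gives an invariant subbundle and is preserved by $\delta(a)$. The trace of $\delta(a)$ on it is zero, since $\h$ has no characters. The operator $\delta(a)-\ad c_p(a)$ is diagonalizable over $\rr$, commutes with $\lieh$ and has trace zero on each submodule. Hence it vanishes. The equivariance follows from uniqueness.
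\end{proof}

Until the end of Section \ref{sec: commutators} we fix a typical component $\mu$ of the ergodic decomposition of $\vol$ under $\exp(\liea)$, and ``almost every'' refers to $\mu$. The $\h$-conjugacy class of $c_p$ is constant over an invariant conull Borel set $\reg\subset M$. We fix a representative $c$ of this class and let
\[
P_c:=\{p\in P: p\text{ lies over }\reg\text{ and }c_p=c\}.
\]
This set is invariant under $\exp(\liea)$. Its fibers over $\reg$ are orbits of the centralizer $\z$ of $c(\liea)$ in $\h$.

For $a\in\liea$ put $\widetilde a:=c(a)-a$. For $\beta\in\liea^*$ let
\[
\lieg^\beta:=\{Y\in\lieg:[\widetilde a,Y]=\beta(a)Y\text{ for all }a\in\liea\},\qquad\lieh^\beta:=\lieh\cap\lieg^\beta .
\]
We call $\beta$ a \textit{weight} if $\lieg^\beta\neq 0$. The weights span $\liea^*$, since $\widetilde a\neq 0$ for $a\neq 0$. The derivative of $p\mapsto pe^a$ sends $Y$ to $\Ad(e^{-a})Y$. So the weights are the Lyapunov exponents of the action on $P$:
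\begin{equation}\label{eq: exponents}
\log|\Ad(e^{-a})Y|_{pe^a}=\beta(a)+o(|a|)\qquad\text{for }p\in P_c,\ Y\in\lieg^\beta\setminus\{0\}.
\end{equation}
An element $a\in\liea$ is \textit{generic} if distinct weights take distinct values on it.

\subsection{Sectors}

By a \textit{ray} we mean an open half-line of $\liea^*$ issuing from $0$ and containing a weight. A \textit{sector} is a set $C$ of consecutive rays, possibly empty, contained in an open half-plane. We write $\beta\in C$ if $\beta$ lies on one of these rays, and set
\[
\lien_C:=\bigoplus_{\beta\in C}\lieg^\beta,\qquad \n_C:=\exp(\lien_C),\qquad \h_C:=\n_C\cap\h .
\]
These are simply connected unipotent groups, normalized by $\z$ and $\exp(\liea)$. We have $\h_C\cap\z=\{1\}$.

For generic $a$, the rays which are negative on $a$ form a sector $C(a)$. A non-empty sector $C$ is the intersection of the sectors $C(a)$ containing it. It can be obtained from any one of them by repeatedly deleting an extreme ray. If $r$ is an extreme ray of $C$ and $C'=C\setminus\{r\}$, then $\n_{C'}$ is normal in $\n_C$ and
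\begin{equation}\label{eq: semidirect}
\n_C=\n_r\ltimes\n_{C'},\qquad\h_C=\h_r\ltimes\h_{C'} .
\end{equation}

\section{Stable leaves}\label{sec: leaves}

\subsection{Moving along a sector}

\begin{lem}\label{lem: leaves}
Let $p\in P_c$ and let $C$ be a sector.
\begin{enumerate}
\item The group $\n_C$ acts at $p$. If $C\subset C(a)$ and $n\in\n_C$, then the distance between $pe^{ta}$ and $pne^{ta}$ tends to zero exponentially as $t\to+\infty$.
\item If $n\in\n_C$ and $pn$ lies over $\reg$, then there is a unique $h\in\h_C$ such that $pnh\in P_c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a$ be generic with $C\subset C(a)$. By (\ref{eq: exponents}), the vectors $Y_t:=\Ad(e^{-ta})Y$ have exponentially small length at $pe^{ta}$, uniformly for $Y$ in a ball of $\lien_C$. For large $t$ the formula
\[
p\exp(Y):=(pe^{ta})\exp(Y_t)e^{-ta}
\]
then makes sense and defines the required lift on that ball. Together with (\ref{eq: small}) this proves (1).

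Let $q=pn$ lie over $\reg$. By (\ref{eq: small}) the norms at $pe^{ta}$ and $qe^{ta}$ are comparable for large $t$. Hence $\ad c(a)$ and $\ad c_q(a)$ define the same increasing filtration of $\lieh$, indexed by the same eigenvalues. This holds for every generic $a$ with $C\subset C(a)$.

Fix one such element $a_0$. The operator $\ad(c_q(a_0)-c(a_0))$ strictly lowers the corresponding filtration, so $c_q(a_0)\in c(a_0)+(\lieh\cap\lien_{C(a_0)})$. The group $\h_{C(a_0)}$ is transitive on this affine space. We thus find $h\in\h_{C(a_0)}$ with $c_{qh}(a_0)=c(a_0)$. Now $c_{qh}=\Ad(k)c$ for some $k\in\h$, and $k$ centralizes $c(a_0)$. As $a_0$ is generic, $k$ preserves each $\lieh^\beta$, and so $c_{qh}=c$.

It remains to see that $h\in\h_C$. Since $\Ad(h)$ carries $c$ to $c_q$, it preserves the filtration attached to any generic $a$ with $C\subset C(a)$. So does $\ad(\log h)$. Applying this operator to $c(a)$ shows that $\log h$ has no component of weight $\beta$ with $\beta(a)>0$. Letting $a$ vary we get $\log h\in\lien_C$. Uniqueness holds because $\h_C\cap\z=\{1\}$.
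\end{proof}

\subsection{Absolute continuity}

The conditional measures of a smooth invariant measure along the stable manifolds of a $C^2$ diffeomorphism are equivalent to the Riemannian measures of these manifolds (Pesin \cite{Pes}, see also \cite[Section 6]{LY}). Invariant functions are almost everywhere constant along stable manifolds. Hence our typical component $\mu$ has the same property for the maps $e^a$, with $a$ in a countable dense subset of $\liea$.

Given a Borel set $E\subset M$, call a point $x\in\reg$ \textit{$C$-full for $E$} if $pn$ lies over $E$ for Haar-almost every $n\in\n_C$. Here $p\in P_c$ is any point over $x$, and the choice does not matter.

\begin{lem}\label{lem: ac}
Let $C$ be a sector. A Borel set $E\subset M$ is conull if and only if almost every point is $C$-full for $E$.
\end{lem}

\begin{proof}
Suppose first that $C=C(a)$, with $a$ generic and in the countable set above. By Lemma \ref{lem: leaves}(1) and a dimension count, $n\mapsto pn$ induces a submersion of $\n_C$ onto an open neighborhood of $x$ in its stable manifold. The claim then follows from the description of the conditional measures.

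Now assume the lemma for $C$, and let $C'$ be obtained by deleting an extreme ray. Let $E'$ be the set of points which are $C'$-full for $E$. Take $p\in P_c$ over a point which is $C$-full for $\reg$. For almost every $n\in\n_C$ there is some $h\in\h_C$ with $pnh\in P_c$. Since $h$ normalizes $\n_{C'}$, the point $pn$ lies over $E'$ if and only if $pnn'$ lies over $E$ for almost every $n'\in\n_{C'}$. By Fubini's theorem, the base point of $p$ is $C$-full for $E$ if and only if it is $C$-full for $E'$. The lemma for $C$ now shows that $E$ is conull if and only if $E'$ is conull.
\end{proof}

Remove from $\reg$ the points which are not $C$-full for $\reg$ for some sector $C$, and repeat this countably many times. We obtain an invariant conull set, still denoted by $\reg$, \textit{every} point of which is $C$-full for $\reg$ for every $C$. We shrink $P_c$ accordingly.

\subsection{Leafwise sections}

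For $p\in P_c$ and a sector $C$ we let
\[
\Sigma_C(p):=\{n\in\n_C:pn\in P_c\}.
\]
By Lemma \ref{lem: leaves}(2), this set meets every coset of $\h_C$ at most once and almost every coset exactly once. It is thus the image of a measurable section of $\n_C\to\n_C/\h_C$, defined almost everywhere. Let $\nu_C(p)$ be the measure class on $\n_C$ obtained by pushing forward the Lebesgue class of $\n_C/\h_C$ under this section. Directly from the definitions,
\begin{equation}\label{eq: equivariance}
\nu_C(pn)=n^{-1}\nu_C(p)\quad\text{and}\quad\nu_C(pg)=g^{-1}\nu_C(p)g
\end{equation}
for $n\in\Sigma_C(p)$ and $g\in\z\exp(\liea)$. The classes $\nu_C(p)$, and the groups attached to them below, depend measurably on $p$.

\section{Commutators}\label{sec: commutators}

\subsection{Product structure}

The next lemma is the main dynamical step.

\begin{lem}\label{lem: rays}
Let $r$ and $r'$ be distinct non-opposite rays, let $p\in P_c$ and let $u'\in\Sigma_{r'}(p)$. Then the sections defining $\Sigma_r(p)$ and $\Sigma_r(pu')$ agree wherever both are defined. In particular $\nu_r(pu')=\nu_r(p)$.
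\end{lem}

\begin{proof}
Let $C$ be the sector with extreme rays $r$ and $r'$, and let $C'=C\setminus\{r\}$. Suppose that $u\in\Sigma_r(p)$ and $uh\in\Sigma_r(pu')$, where $h\in\h_r$. We must show that $h=1$.

Put $q:=pu\in P_c$ and $n:=u^{-1}u'u$. By (\ref{eq: semidirect}) we have $n\in\n_{C'}$. Moreover $qnh=pu'uh\in P_c$, so $qn$ lies over $\reg$. Lemma \ref{lem: leaves}(2), applied to $q$ and $C'$, gives $h'\in\h_{C'}$ with $qnh'\in P_c$. Uniqueness for the sector $C$ yields $h=h'$. Hence $h\in\h_r\cap\h_{C'}=\{1\}$.
\end{proof}

We write $\nu*\nu'$ for the image of the product of two measure classes under multiplication.

\begin{cor}\label{cor: product}
Let $r_1,\dots,r_s$ be the rays of a sector $C$, listed clockwise or counterclockwise. Then $\nu_C(p)=\nu_{r_1}(p)*\dots*\nu_{r_s}(p)$ for every $p\in P_c$.
\end{cor}

\begin{proof}
We argue by induction on $s$, and let $C'=C\setminus\{r_1\}$. By (\ref{eq: semidirect}) there is a smooth fibration $\n_C/\h_C\to\n_{r_1}/\h_{r_1}$. Its fiber over $u\h_{r_1}$ is identified with $\n_{C'}/\h_{C'}$ by $n\mapsto un\h_C$. If $u\in\Sigma_{r_1}(p)$, the part of $\Sigma_C(p)$ over this fiber is $u\Sigma_{C'}(pu)$, up to a null set. Lemma \ref{lem: rays} and the induction hypothesis give $\nu_{C'}(pu)=\nu_{C'}(p)$. By Fubini's theorem $\nu_C(p)=\nu_{r_1}(p)*\nu_{C'}(p)$.
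\end{proof}

Using both orderings, we obtain
\begin{equation}\label{eq: two orders}
\nu_C(p)=\nu_r(p)*\nu_{C'}(p)=\nu_{C'}(p)*\nu_r(p)
\end{equation}
whenever $r$ is an extreme ray of $C$ and $C'=C\setminus\{r\}$.

\subsection{Invariance groups}

Let $\I_C(p)$ be the stabilizer of $\nu_C(p)$ for the action of $\n_C$ by left translations. If $\sigma$ denotes the section defining $\nu_C(p)$, then $k\in\I_C(p)$ if and only if $\sigma(ky)=k\sigma(y)$ for almost every $y\in\n_C/\h_C$. The action of $\n_C$ on measurable sections is continuous for convergence in measure, so $\I_C(p)$ is closed.

\begin{lem}\label{lem: invariance groups}
For almost every $p\in P_c$ and every sector $C$ the following hold.
\begin{enumerate}
\item The group $\I_C(p)$ is connected.
\item We have $\I_C(p)\cap\h=\{1\}$.
\item If $r$ is a ray of $C$, then $\I_C(p)\cap\n_r\subset\I_r(p)$.
\end{enumerate}
\end{lem}

\begin{proof}
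(1) Let $\ell(p)\in(0,\infty]$ be the infimum of $|\log k|_p$ over the elements $k$ of $\I_C(p)$ outside its identity component. By (\ref{eq: equivariance}) the function $\ell$ descends to $\reg$. If $\ell(p)$ is finite and $C\subset C(a)$, then (\ref{eq: exponents}) and (\ref{eq: equivariance}) give $\ell(pe^{ta})\to 0$ as $t\to+\infty$. Poincar\'e recurrence shows that $\ell$ is almost everywhere infinite.

(2) By Fubini's theorem, almost every $y\in\n_C/\h_C$ satisfies $\sigma(ky)=k\sigma(y)$ for Haar-almost every $k\in\I_C(p)$. Suppose that $k_0\in\I_C(p)$ fixes such a point $y$. Choosing $k$ so that the identity holds for both $k$ and $kk_0$, we get
\[
k\sigma(y)=\sigma(ky)=\sigma(kk_0y)=kk_0\sigma(y).
\]
So $k_0=1$. In other words, $n^{-1}\I_C(p)n\cap\h_C=\{1\}$ for $\nu_C(p)$-almost every $n$. Since $n^{-1}\I_C(p)n=\I_C(pn)$, Lemma \ref{lem: ac} gives (2).

(3) Let $r'$ be an extreme ray of $C$ and $C'=C\setminus\{r'\}$. The projection $\n_C=\n_{C'}\n_{r'}\to\n_{C'}$ commutes with left translations by $\n_{C'}$. By (\ref{eq: two orders}) it sends $\nu_C(p)$ to $\nu_{C'}(p)$. Therefore $\I_C(p)\cap\n_{C'}\subset\I_{C'}(p)$. Now delete extreme rays until only $r$ is left.
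\end{proof}

For a ray $r$, let $\s_r(p)$ be the smallest connected closed subgroup of $\n_r$ which is conull for $\nu_r(p)$, and let $\lies_r(p)$ be its Lie algebra. By (\ref{eq: equivariance}) the spaces $\lies_r(p)$ form a measurable subbundle invariant under the derivative of the action. Hence for almost every $p$ we have
\[
\lies_r(p)=\bigoplus_{\beta\in r}\lies^\beta,\qquad\text{where }\lies^\beta:=\lies_r(p)\cap\lieg^\beta .
\]
For $\gamma\neq 0$ we set
\begin{equation}\label{eq: i}
\liei^\gamma:=\sum[\lies^\beta,\lies^{\beta'}],
\end{equation}
the sum being taken over the \textit{linearly independent} pairs $\beta,\beta'$ with $\beta+\beta'=\gamma$.

\begin{prop}\label{prop: commutators}
For almost every $p\in P_c$ and every $\gamma\neq 0$,
\begin{equation}\label{eq: three properties}
\lies^\gamma+\lieh^\gamma=\lieg^\gamma,\qquad\liei^\gamma\subset\lies^\gamma,\qquad\liei^\gamma\cap\lieh=0 .
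\end{equation}
\end{prop}

\begin{proof}
We omit $p$ from the notation when possible. The orbit of the base point of $\n_r/\h_r$ under $\s_r$ is conull, hence open. This gives the first identity.

Let $r$ and $r'$ be distinct non-opposite rays. Let $C$ be the sector with these extreme rays, and let $C^\circ=C\setminus\{r,r'\}$. By Lemma \ref{lem: rays} and Fubini's theorem, for $\nu_r\times\nu_{r'}$-almost every $(u,u')$ both points
\[
q:=puu'\quad\text{and}\quad q':=pu'u
\]
belong to $P_c$. We have $q'=qk$, where $k:=(uu')^{-1}u'u$ lies in $\n_{C^\circ}$ by (\ref{eq: semidirect}). Lemma \ref{lem: rays} and Corollary \ref{cor: product} show that $\nu_{C^\circ}$ is the same at $p$, $q$ and $q'$. By (\ref{eq: equivariance}) it follows that $k\in\I_{C^\circ}(p)$.

Next apply (\ref{eq: two orders}) to the sector $C^\circ\cup\{r\}$ and disintegrate over $\n_r$. We find that $u\nu_{C^\circ}=\nu_{C^\circ}u$ for $\nu_r$-almost every $u$, and such a $u$ normalizes $\I_{C^\circ}$. In a simply connected nilpotent group, normalizers of connected subgroups and centralizers of elements are connected. So $\s_r$ normalizes $\I_{C^\circ}$, and likewise $\s_{r'}$ does. In the quotient of the normalizer by $\I_{C^\circ}$, almost every pair $(u,u')$ commutes. By minimality of $\s_{r'}$, and then of $\s_r$, the images of these two groups commute. Thus $[\lies_r,\lies_{r'}]$ lies in the Lie algebra of $\I_{C^\circ}$.

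Let $t$ be the ray containing $\gamma$. By Lemma \ref{lem: invariance groups}(3), every summand in (\ref{eq: i}) lies in the Lie algebra of $\I_t$. This group meets $\h$ trivially by Lemma \ref{lem: invariance groups}(2). It is contained in $\s_t$, since it preserves a measure class carried by $\s_t$. This proves the other two assertions.
\end{proof}

\section{Graded subalgebras}\label{sec: algebra}

In this section $c:\liea\to\lieh$ is any linear map whose values are commuting hyperbolic elements. We keep the notation $\widetilde a$, $\lieg^\beta$ and $\lieh^\beta$.

\begin{lem}\label{lem: whole algebra}
Assume that $\liea$ is non-tangent to $\h$. Let $\liel\subset\lieg$ be a subalgebra normalized by every $\widetilde a$, and suppose that $\liel+\lieh$ contains $\lieg^\beta$ for all $\beta\neq 0$. Then $\liel=\lieg$.
\end{lem}

\begin{proof}
The algebra $\liel$ is non-zero, because $\lieh$ commutes with $\liea$ while the spaces $\lieg^\beta$, $\beta\neq 0$, generate $\lieg$. Suppose that $\liel\neq\lieg$. Then $\liel$ is not an ideal, so the line $\Lambda^{\dim\liel}\liel_\cc$ is not $\g_\cc$-invariant. Projecting it to an irreducible summand, we find $\lambda\neq 0$ and a non-zero vector $v\in V_\lambda$ whose line is preserved by $\liel$ and by every $\widetilde a$.

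The ring $\bigoplus_\eta V_\eta^*$, with the Cartan product, is an integral domain. By multiplying powers of the vectors in Definition \ref{dfn: nontangent}, we obtain $k\geq 1$ and two $\lieh$-invariant eigenvectors $\alpha,\alpha'\in V_{k\lambda}^*$ of $\liea$ with different weights. Let $w\in V_{k\lambda}$ be the Cartan component of $v^{\otimes k}$. It is non-zero, as one sees by pairing with $\xi^{\otimes k}$ for a translate $\xi$ of a highest weight vector of $V_\lambda^*$ with $\xi(v)\neq 0$. The stabilizer $\mathsf L<\g_\cc$ of the line $\cc w$ has a Lie algebra containing $\liel$ and every $\widetilde a$.

By irreducibility, the functions $F(g):=\alpha(g^{-1}w)$ and $F'(g):=\alpha'(g^{-1}w)$ on $\g_\cc$ are not identically zero. They are right invariant under the connected group $\h_\cc$ with Lie algebra $\lieh_\cc$, and they transform on the left under $\mathsf L$ by the same character. Their quotient $\Phi=F/F'$ satisfies
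\[
\Phi(lge^ah)=e^{\chi(a)}\Phi(g)\qquad(l\in\mathsf L,\ a\in\liea,\ h\in\h_\cc)
\]
for some non-zero $\chi\in\liea^*$.

Let $\g^0<\g_\cc$ be the connected subgroup with Lie algebra $\lieg^0_\cc$. Since $\liel+\lieg^0+\lieh=\lieg$, the set $\mathsf L\g^0\h_\cc$ has non-empty interior. Hence $FF'$ is non-zero at some point $g\in\g^0$. This point commutes with $e^{\widetilde a}=e^{-a}e^{c(a)}\in\mathsf L$, and so
\[
\Phi(g)=\Phi(e^{\widetilde a}g)=\Phi(ge^{-a}e^{c(a)})=e^{-\chi(a)}\Phi(g)
\]
for all $a\in\liea$. This contradicts $\chi\neq 0$.
\end{proof}

\begin{prop}\label{prop: zero}
Assume that $\liea$ is non-tangent to $\h$. Let $\lies^\beta\subset\lieg^\beta$, for $\beta\neq 0$, be subspaces satisfying \textup{(\ref{eq: three properties})}, where $\liei^\gamma$ is given by \textup{(\ref{eq: i})}. Then $c=0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem: whole algebra}, the spaces $\lies^\beta$ generate $\lieg$. We claim that
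\[
\liei:=\sum_{\gamma\neq 0}\liei^\gamma+\sum_{\gamma\neq 0}[\liei^\gamma,\lies^{-\gamma}]
\]
is an ideal. It suffices to check stability under each $\ad\lies^\delta$.

First we show that $[\liei^\gamma,\lies^\delta]\subset\liei^{\gamma+\delta}$ if $\delta\neq-\gamma$. For $\delta\notin\rr\gamma$ this follows from $\liei^\gamma\subset\lies^\gamma$. For $\delta\in\rr\gamma$, take an independent pair with $\beta+\beta'=\gamma$. Neither $\beta$ nor $\beta'$ lies on $\rr\gamma$. The Jacobi identity gives
\[
[[\lies^\beta,\lies^{\beta'}],\lies^\delta]\subset[\liei^{\beta+\delta},\lies^{\beta'}]+[\lies^\beta,\liei^{\beta'+\delta}].
\]
The two pairs of weights on the right are independent, because their sum is a non-zero element of $\rr\gamma$. So the right-hand side lies in $\liei^{\gamma+\delta}$.

Next we show that $[[\liei^\gamma,\lies^{-\gamma}],\lies^\delta]\subset\liei^\delta$. For $\delta\notin\rr\gamma$ this is immediate from the Jacobi identity. For $\delta\in\rr\gamma$, the displayed inclusion with $-\gamma$ in place of $\delta$ gives
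\[
[[\lies^\beta,\lies^{\beta'}],\lies^{-\gamma}]\subset[\liei^{-\beta'},\lies^{\beta'}]+[\lies^\beta,\liei^{-\beta}].
\]
As $\delta$ lies on neither $\rr\beta$ nor $\rr\beta'$, we are back in the previous case. The claim is proved.

Suppose that $\liei=0$. For each line of $\liea^*$, consider the subalgebra generated by the $\lies^\beta$ with $\beta$ on that line. These subalgebras commute with one another and generate $\lieg$, so they are ideals. Since $\lieg$ is simple, one of them is all of $\lieg$. Then all weights lie on a line, whereas they span $\liea^*$.

Hence $\liei=\lieg$, and comparing weights gives $\liei^\gamma=\lieg^\gamma$ for all $\gamma\neq 0$. By (\ref{eq: three properties}) we have $\lieh^\gamma=0$ for all $\gamma\neq 0$. Thus $c(\liea)$ is central in $\lieh$, and $c=0$.
\end{proof}

\section{Non-existence of compact forms}\label{sec: nonexistence}

\subsection{The exponents cannot vanish}

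We need the following standard results, for a $C^2$ diffeomorphism $f$ of a closed manifold and an invariant probability measure $m$. The entropy $h_m(f)$ is at most the integral of the sum of the positive Lyapunov exponents (Ruelle \cite{Rue}), with equality if $m$ is smooth (Pesin \cite{Pes}). Whenever equality holds, the conditional measures of $m$ on unstable manifolds are absolutely continuous, and their densities $\rho$ satisfy
\begin{equation}\label{eq: densities}
\frac{\rho(y)}{\rho(x)}=\prod_{i\geq 1}\frac{J^u(f^{-i}x)}{J^u(f^{-i}y)},
\end{equation}
where $J^u$ is the unstable Jacobian (Ledrappier-Young \cite[Theorem A and Corollary 6.1.4]{LY}).

\begin{prop}\label{prop: nonzero}
It is not possible that $c_p=0$ over $\vol$-almost every point of $M$.
\end{prop}

\begin{proof}
Suppose otherwise, and fix a generic $a\in\liea$. Let $\lieu^+$ and $\lieu^-$ be the sums of the eigenspaces of $-\ad a$ with positive and negative eigenvalues. These subalgebras generate $\lieg$. The group $\h$ normalizes them and acts on each with determinant one.

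Let $\q$ be a minimal parabolic subgroup of $\h$, with Lie algebra $\mathfrak q$. Since $\h$ is non-compact, the identity component of $\q$ is not unimodular. The manifold $B:=P/\q$ is compact, and $e^a$ induces a diffeomorphism $f$ of it. By averaging we find an $f$-invariant probability measure $m$ on $B$ which projects to $\vol$.

As $c_p=0$, the Lyapunov exponents of $m$ are the eigenvalues of $-\ad a$ on $\lieg/\mathfrak q$, and those of $\vol$ are its eigenvalues on $\lieg/\lieh$. The non-zero ones are the same in both cases, with the same multiplicities. The entropy of $m$ is at least that of its factor $\vol$. Hence equality holds in Ruelle's inequality for $m$, both for $f$ and for $f^{-1}$.

The algebra $\lieu^+$ defines a smooth foliation of $B$. By Lemma \ref{lem: leaves}(1) and a dimension count, its leaves give the unstable manifolds of $m$. Haar measure on $\exp(\lieu^+)$ induces a well defined volume on the leaves, for which the Jacobian of $f$ is constant. By (\ref{eq: densities}), the conditional measures of $m$ on the leaves are multiples of this volume.

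Now lift $m$ to the Radon measure $\widetilde m$ on $P$ defined by
\[
\int\varphi\,d\widetilde m:=\int_B\int_\q\varphi(pq)\,dq\,dm(p\q),
\]
where $dq$ is a left Haar measure. Over a foliation box we may write points of $P$ as $tuq$, with $t$ in a transversal, $u$ near $1$ in $\exp(\lieu^+)$ and $q\in\q$. In these coordinates $\widetilde m=d\tau(t)\,du\,dq$ for some measure $\tau$. Since $tuq\cdot u'=t\,u(qu'q^{-1})\,q$, the local flows of $\lieu^+$ preserve $\widetilde m$. That is,
\[
\int Y\varphi\,d\widetilde m=0\qquad\text{for all }\varphi\in C_c^\infty(P)
\]
and all $Y\in\lieu^+$. Applying the argument to $f^{-1}$ gives the same identity for $Y\in\lieu^-$.

The vector fields satisfying this identity form a Lie algebra, so it holds for every $Y\in\lieg$. In particular the identity component of $\q$ preserves $\widetilde m$. But by construction $\q$ rescales $\widetilde m$ according to its modular function. This is a contradiction.
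\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Suppose that a closed manifold $M$, which we may take connected, is locally modelled on $\g/\h$. Let $\liea$ be a split plane centralizing $\h$ and non-tangent to it. For a typical ergodic component $\mu$ of $\vol$, Proposition \ref{prop: commutators} provides subspaces $\lies^\beta$ satisfying (\ref{eq: three properties}). Proposition \ref{prop: zero} then shows that the map $c$ attached to $\mu$ is zero. Hence $c_p=0$ over $\vol$-almost every point, which contradicts Proposition \ref{prop: nonzero}.
\end{proof}

\section{Examples}\label{sec: examples}

\subsection{Subgroups of the special linear group}\label{subsec: linear}

Let $\h<\SL_m(\kk)$ be connected, non-compact and semisimple. Call an integer $0\leq j\leq m$ \textit{good} if some $\h$-invariant homogeneous complex polynomial of positive degree is not identically zero on the cone of decomposable vectors in $\Lambda^j\cc^m$. The integers $0$ and $m$ are always good.

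\begin{prop}\label{prop: linear}
Suppose that, of any two consecutive integers between $0$ and $m$, at least one is good. If $n\geq m+2$, then no closed manifold is locally modelled on $\SL_n(\kk)/\h$.
\end{prop}

\begin{proof}
If $j$ is good for $\cc^m$, then $j$ and $j+1$ are good for $\cc^m\oplus\cc$, with $\h$ acting trivially on the last summand. We may therefore assume that $n=m+2$. Write $\cc^n=\cc e_1\oplus\cc e_2\oplus\cc^m$. Let $\liea$ consist of the real diagonal matrices acting on these summands by $t_1$, $t_2$ and $t_0:=-(t_1+t_2)/m$.

The module $V_{d\omega_k}^*$ is the space of polynomial functions of degree $d$ on the cone of decomposable vectors in $\Lambda^k\cc^n$. For $J\subset\{1,2\}$, the component of such a vector in $e_J\wedge\Lambda^{k-|J|}\cc^m$ is again decomposable, and every decomposable value occurs. If $k-|J|$ is good, we thus get a non-zero $\lieh$-invariant function. It is an eigenvector of $\liea$, and its weight divided by its degree is
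\[
-\sum_{i\in J}t_i-(k-|J|)\,t_0 .
\]
If $k-1$ is good we use $J=\{1\}$ and $J=\{2\}$. Otherwise $k-2$ and $k$ are both good, and we use $J=\{1,2\}$ and $J=\emptyset$. In either case the two displayed linear forms differ. Raising the two functions to a common degree verifies Definition \ref{dfn: nontangent} for $\omega_k$.

When $\kk=\cc$ the group $\g_\cc$ has a second simple factor, whose fundamental weights are handled by complex conjugation. Theorem \ref{thm: main} now applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: forms}]
For a symmetric form, the Gram determinant shows that every $j$ is good. For a skew-symmetric form, the Pfaffian shows that every even $j$ is good.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: irreducible}]
Let $\overline\h$ be the Zariski closure of $\h$ in $\SL_m(\cc)$. If $j$ is not good, then $\overline\h\times\SL_j(\cc)$ has no non-constant invariant polynomial on $\cc^m\otimes\cc^j$. Hence $\overline\h\times\GL_j(\cc)$ has an open orbit there and no non-constant relative invariant. Passing to the dual module exchanges $j$ and $m-j$, so we may assume $1\leq j\leq m/2$.

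By the classification of irreducible prehomogeneous vector spaces (Sato-Kimura \cite[\S 7]{SK}), the only possibilities with $\overline\h$ simple are the following, up to automorphisms:
\begin{itemize}
\item $\SL_m$ acting on $\cc^m$, with any $j$;
\item $\SL_{2l+1}$ acting on $\Lambda^2\cc^{2l+1}$, with $l\geq 2$ and $j\in\{1,2\}$;
\item the symplectic group acting on $\cc^m$, with $j$ odd;
\item $\mathsf{Spin}_{10}$ acting on a half-spin module, with $j=1$.
\end{itemize}
Two consecutive integers can fail to be good only in the first case with $m\geq 3$ and in the second case. Proposition \ref{prop: linear} finishes the proof.
\end{proof}

\begin{ex}\label{ex: failure}
Let $\g=\SL_{m+2}(\rr)$ and $\h=\SL_m(\rr)$ with $m\geq 3$, and let $\liea$ be as above. We show that the conclusion of Lemma \ref{lem: whole algebra} fails for a suitable $c$. Choose basis vectors $f_1,f_2$ of $\rr^m$ and a diagonal $c$ such that $\widetilde a$ has the same eigenvalue on $f_i$ as on $e_i$. This is possible because $m\geq 3$. The stabilizer $\liel$ of the plane spanned by $e_1+f_1$ and $e_2+f_2$ contains every $\widetilde a$. It satisfies $\liel+\lieh=\lieg$, and yet $\liel\neq\lieg$.
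\end{ex}

\subsection{Subgroups fixed by an involution}\label{subsec: involutions}

\begin{cor}\label{cor: involution}
Assume that $\lieg_\cc$ is simple, and let $\theta$ be an involution of $\lieg_\cc$ acting by $-1$ on some Cartan subalgebra. Suppose that $\theta$ fixes $\lieh$ pointwise and acts by $-1$ on a split plane $\liea$ centralizing $\h$. Then no closed manifold is locally modelled on $\g/\h$.
\end{cor}

\begin{proof}
Let $\lieg_\cc=\mathfrak k\oplus\mathfrak p$ be the eigenspace decomposition of $\theta$, and let $\omega$ be a fundamental weight. By the Cartan-Helgason theorem, $V_{2\omega}^*$ contains a non-zero $\mathfrak k$-invariant vector $\alpha$. The components of $\alpha$ in the weight spaces of $\liea$ are $\lieh$-invariant. If only one of them were non-zero, the line $\cc\alpha$ would be preserved by $\mathfrak k$ and by the $\mathfrak k$-submodule of $\mathfrak p$ generated by $\liea$. Proper submodules of $\mathfrak p$ consist of nilpotent elements, so this submodule is $\mathfrak p$. The line would then be $\lieg_\cc$-invariant, which is absurd. Hence $\liea$ is non-tangent to $\h$, and Theorem \ref{thm: main} applies.
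\end{proof}

\begin{ex}
Let $\g$ be split, of any type. Let $\theta$ be an involution of $\lieg$ acting by $-1$ on a split Cartan subalgebra, and let $\liea$ be any plane in that subalgebra. Corollary \ref{cor: involution} applies to every connected non-compact semisimple subgroup whose Lie algebra is fixed by $\theta$ and commutes with $\liea$. For $\g=\SL_{p+q+2}(\rr)$ with $p,q\geq 1$ and $p+q\geq 3$, this recovers the case $\h=\mathsf{SO}_0(p,q)$ of Corollary \ref{cor: forms}.
\end{ex}

\end{document}
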